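\documentclass{article}
\usepackage{times,amssymb,amsmath,amsthm,mathrsfs}

\def\R{\mathbb R}
\def\H{\mathcal H}
\def\A{\mathscr A}
\def\dom{\mathcal D}
\def\e{\mathrm e}
\def\d{\mathrm d}
\def\one{\mathbf 1}
\def\Ran{\mathop{\mathrm{Ran}}\nolimits}
\def\supp{\mathop{\mathrm{supp}}\nolimits}
\def\slim{\mathop{\hbox{\rm s-lim}}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title{\Large\textbf{Asymptotic completeness for three relativistic particles\\ with Coulomb interactions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study three particles in $\R^3$ with kinetic energies $\sqrt{P_j^2+m_j^2}$ and Coulomb
interactions $g_{ij}|Q_i-Q_j|^{-1}$ of arbitrary signs, with $\sum|g_{ij}|<1$. All three particles
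are dynamical. For every value of the total momentum we construct modified wave operators
for the free channel and for all the channels containing a bound pair, and we prove that they are
asymptotically complete at all energies. In particular the scattering operator is unitary and there
is no singular continuous spectrum. No spectral assumption is made on the subsystems.

The proof needs neither Galilean invariance nor a Mourre estimate. It rests on a monotonicity formula
involving the Legendre transform of the kinetic energy, and on a bound for the velocity of a pair
near its ionisation threshold.
\end{abstract}

\section{Introduction and main results}\label{Intro}

The theory of time delay for a dispersive free Hamiltonian $h(P)$, developed in \cite{Tie09} and put
in abstract form in \cite{RT12}, starts from the hypothesis that the wave operators exist and are
complete. For one particle this is classical. But the symmetrised time delay at the centre of that
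theory was designed for many-body collisions \cite{BO79,Smi60}, and as soon as three dispersive
particles are present, completeness is itself the main difficulty. The aim of this article is to
prove it for the basic long-range example, the relativistic three-body Coulomb problem
\begin{equation}\label{model}
\sum_{j=1}^3h_j(P_j)+\sum_{i<j}\frac{g_{ij}}{|Q_i-Q_j|},\qquad h_j(p):=\sqrt{p^2+m_j^2}.
\end{equation}

We fix the total momentum $K\in\R^3$. Then \eqref{model} becomes an operator
$H=H_0+V_{12}+V_{13}+V_{23}$ in $\H:=\mathsf L^2(X)$, where $X\simeq\R^6$ is the space of
configurations modulo translations and $H_0=h(P)$. For a pair $a\in\{12,13,23\}$, the operator
$H_a:=H_0+V_a$ commutes with the total momentum $\xi$ of the pair. Let $H_a(\xi)$ be its fibers, and
let $\Pi_a$ be the projection onto the direct integral of their pure point subspaces. If
$\lambda(\xi)$ is an eigenvalue of $H_a(\xi)$, its gradient $\lambda'(\xi)$ is the velocity of the
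bound pair relative to the third particle. On the corresponding eigenspace we set
$$
\Gamma_{12}:=\frac{g_{13}+g_{23}}{|\lambda'(\xi)|},
$$
and similarly for the other pairs. For the free channel $a=0$ we set $\Pi_0:=1$ and
$\Gamma_0:=\sum_{i<j}g_{ij}|h_i'(P_i)-h_j'(P_j)|^{-1}$. Following Dollard \cite{Dol64}, the wave
operators are
\begin{equation}\label{waveop}
W_a^\pm:=\slim_{t\to\pm\infty}\e^{itH}\e^{-itH_a}\e^{\mp i\ln|t|\,\Gamma_a}\Pi_a.
\end{equation}

For Schr\"odinger operators, completeness is due to Enss \cite{Ens85} for three particles, to Sigal
and Soffer \cite{SS87} and Graf \cite{Gra90} for $N$ particles with short-range forces, and to
Derezi\'nski \cite{Der93} for long-range forces. These proofs use the quadratic form of the kinetic
energy in an essential way: it separates the centre of mass of a cluster from its internal motion, and
it makes the relevant commutators positive. In the dispersive case one knows Mourre estimates
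\cite{Dam97,Der90,Ger91}, completeness for charge transfer models \cite{Zie97}, and completeness at
negative energies for a particular short-range three-body model \cite{BS19}. The closest work is that
of Soffer and Wu \cite{SW23}. They treat three particles with general dispersion relations and
potentials $O(|x|^{-5})$. They assume, among other things, that the pairs have no threshold eigenvalue
or resonance at any momentum and satisfy local decay estimates. Coulomb forces lie outside that
setting. They are of long range, and an attractive pair has infinitely many bound states, each with
its own dispersion relation, accumulating at the threshold.

Our main result, Theorem \ref{main}, is the following. If $m_j>0$ and $\sum_{i<j}|g_{ij}|<1$, then
for every $K\in\R^3$ the limits \eqref{waveop} exist and
\begin{equation}\label{AC}
\H=\H_{\rm pp}(H)\oplus\Ran W_0^\pm\oplus\Ran W_{12}^\pm\oplus\Ran W_{13}^\pm\oplus\Ran W_{23}^\pm.
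\end{equation}
With the physical value of the fine structure constant, this covers the positronium ion, the molecular
ion $\mathrm H_2^+$, and two-electron atoms and ions with a moving nucleus of charge $Z\le68$.

In Section \ref{Pairs} we describe the spectrum of a pair. We also show that a pair whose internal
energy lies in $[-\varepsilon,\varepsilon]$ moves, up to an error $O(\varepsilon^{1/6})$, like a single
free particle of mass $m_i+m_j$. In Section \ref{Wave} we construct the wave operators, and we deduce
from this bound that no pair can leave with an internal energy tending to zero. This is the scenario
which could produce additional channels under long-range forces. Section \ref{Prop} contains two
propagation estimates, and Section \ref{Completeness} contains the proof of \eqref{AC}.

The substitute for Galilean invariance is the inequality
\begin{equation}\label{key}
\frac\d{\d t}\big\langle\e^{-itH}\psi,\big[tH-A+t\Lambda(Q/t)\big]\e^{-itH}\psi\big\rangle
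\le\frac Ct\,\|\psi\|^2,
\end{equation}
where $A$ is the generator of dilations and $\Lambda$ is a suitable smooth convex minorant of the
Legendre transform of $h$. It forces $Q/t$ to approach the velocity $h'(P)$ whenever the particles are
far apart, and its only input on the kinetic energy, besides regularity, is convexity. For quadratic
$h$, observables of this type go back to Enss \cite{Ens83}, whose general strategy we follow. We also
borrow the intermediate wave operators of Deift and Simon \cite{DS77}, and the shrinking energy
cut-offs used in long-range scattering \cite{Ens85,SS94}; see also \cite{DG97}.

The method does not cover four or more particles, where bound pairs can rearrange far from the other
particles. Nor do we study the time delay itself, which for Coulomb forces requires a logarithmic
renormalisation \cite{BGG83}. What we obtain is the unitary scattering operator on which such a study
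has to rest.

\section{Two-body Hamiltonians}\label{Pairs}

In this section we fix the notation and analyse the operators $H_a$. The following is assumed
throughout.

\begin{Assumption}\label{ass}
One has $m_1,m_2,m_3>0$, $g_{ij}\in\R$, $|g_{12}|+|g_{13}|+|g_{23}|<1$, and $K\in\R^3$.
\end{Assumption}

We write $x_{ij}:=x_i-x_j$. Statements about pairs are given for $a=12$, in the coordinates
$$
y:=x_{12},\qquad z:=\nu_1x_1+\nu_2x_2-x_3,\qquad\nu_i:=m_i/(m_1+m_2).
$$
Thus $x_{13}=z+\nu_2y$ and $x_{23}=z-\nu_1y$. The dual variables are $p=(k,\xi)$, and
$$
h(p)=h_1(\nu_1\xi+k)+h_2(\nu_2\xi-k)+h_3(K-\xi).
$$
The same letters denote the components of the operators $Q=(y,z)$ and $P=(k,\xi)$. The function $h$
is strictly convex, $h(p)\asymp\langle p\rangle$, and its derivatives of order $\ge1$ are bounded, as
is $p\cdot h'(p)-h(p)$. The velocity operator is $v:=h'(P)$.

Hardy's inequality gives
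$$
\big\||x_{ij}|^{-1}\varphi\big\|\le\big\||P_i-P_j|\varphi\big\|
\le\big\|\big(h_i(P_i)+h_j(P_j)\big)\varphi\big\|.
$$
Hence $H$, $H_a$ and $H_a(\xi)$ are selfadjoint on the Sobolev space $\H^1$, and
$H_{12}(\xi)\ge h_3(K-\xi)$. For $a\in\{0,12,13,23\}$ the function $I_a:=H-H_a$ is homogeneous of
degree $-1$ and smooth on
$$
\Omega_a:=\{x\in X\mid x_{ij}\ne0\textrm{ for all }ij\ne a\}.
$$

We denote by $C^\infty_{\rm b}$ the smooth functions which are bounded together with all their
derivatives, and by $\A$ the algebra of bounded operators whose iterated commutators with $Q$ are
bounded. The symbol $O(r)$ stands for an operator of norm at most $Cr$. The commutator estimates that
we need are collected in the appendix. Finally we fix a nondecreasing $\theta\in C^\infty(\R)$, equal
to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\sqrt{(\theta^2)'}$ smooth, and we put
$\theta_R(y):=\theta(|y|/R-1)$.

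For fixed $\xi$, the function $h$ attains its minimum at $k=0$. We set
$$
\Sigma(\xi):=h(0,\xi)=\sqrt{\xi^2+(m_1+m_2)^2}+h_3(K-\xi),\qquad
\omega(k,\xi):=h(k,\xi)-\Sigma(\xi).
$$
The internal energy of the pair is $E:=\omega(P)+V_{12}=H_{12}-\Sigma(\xi)$, with fibers $E(\xi)$ in
$\mathsf L^2(\R^3_y)$. Let $q(k):=\min\{|k|,1\}$ and $b:=k\cdot\partial_k\omega-\omega$. Both $\omega$
and $b$ increase along rays in $k$ and have a nondegenerate minimum $0$ at $k=0$. So, for $\xi$ in a
bounded set,
\begin{equation}\label{symbols}
|\omega'|\le Cq,\qquad q^2\le C\omega,\qquad q^2\le Cb,\qquad b\le C,
\end{equation}
where $\omega'$ is the gradient in $(k,\xi)$.

\begin{Lemma}\label{threshold}
\begin{enumerate}
\item[(a)] The negative spectrum of $E(\xi)$ is discrete, and $E(\xi)$ has no eigenvalue in
$[0,\infty)$.
\item[(b)] For $\xi$ in a bounded set and $0<\varepsilon\le1$, one has
$\big\|q(k)\one_{[-\varepsilon,\varepsilon]}(E(\xi))\big\|\le C\varepsilon^{1/6}$.
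\end{enumerate}
\end{Lemma}

\begin{proof}
We omit $\xi$. Let $A_y:=\frac12(y\cdot k+k\cdot y)$. By the homogeneity of $V_{12}$,
\begin{equation}\label{dilation}
\e^{-isA_y}E\,\e^{isA_y}=\e^s\Big(E+\int_0^s\d\tau\,\e^{-\tau}b(\e^\tau k)\Big),
\qquad\textrm{so that}\qquad i[E,A_y]=E+b(k).
\end{equation}
Since $[E,\theta_L]$ and $\theta_LV_{12}$ are $O(L^{-1})$, we also have for $L\ge1$ and
$\varphi\in\H^1$
\begin{equation}\label{exterior}
0\le\langle\theta_L\varphi,\omega(k)\theta_L\varphi\rangle
\le\mathrm{Re}\,\langle\theta_L\varphi,\theta_LE\varphi\rangle+CL^{-1}\|\varphi\|^2.
\end{equation}

(a) Let $\varphi_n$ be a singular Weyl sequence at a point $e$. It is bounded in $\H^1$, so
$(1-\theta_L)\varphi_n\to0$, and \eqref{exterior} gives $e\ge-C/L$ for all $L$. If $\varphi$ is a
normalised eigenvector with eigenvalue $e$, the virial theorem and \eqref{dilation} give
$e=-\langle\varphi,b(k)\varphi\rangle<0$, as in the one-body case \cite{Her77}.

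(b) Let $\|\varphi\|=1$ and $\|E\varphi\|\le\varepsilon$, so that $\|\varphi\|_{\H^1}\le C$. Put
$L:=\varepsilon^{-2/3}$. By \eqref{symbols} and \eqref{exterior},
\begin{equation}\label{ext2}
\|q(k)\theta_L\varphi\|+\|q(k)\theta_{2L}\varphi\|\le CL^{-1/2}.
\end{equation}
Since $\theta_L=1$ on $\supp\theta_{2L}'$, Lemma \ref{comm} gives
$i[E,\theta_{2L}]=\theta_{2L}'\cdot(\partial_k\omega)(k)\,\theta_L+O(L^{-2})$. Therefore
$\varphi_1:=(1-\theta_{2L})\varphi$ satisfies
$$
\|E\varphi_1\|\le\varepsilon+CL^{-3/2}\le C\varepsilon,\qquad\|A_y\varphi_1\|\le CL.
$$
It follows from \eqref{symbols} and \eqref{dilation} that
$$
\|q(k)\varphi_1\|^2\le C\langle\varphi_1,b(k)\varphi_1\rangle
\le C\|E\varphi_1\|\big(1+\|A_y\varphi_1\|\big)\le C\varepsilon^{1/3}.
$$
Together with \eqref{ext2}, this proves the claim.
\end{proof}

We turn to the negative eigenvalues. A \emph{branch} consists of a shell
$\mathcal O=\{r_1<|\xi|<r_2\}$, a real analytic function $\lambda$ on $\mathcal O$ such that
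$\lambda-\Sigma$ is radial and negative, and a real analytic family of nonzero finite rank orthogonal
projections $\Pi(\xi)$ such that $H_{12}(\xi)\Pi(\xi)=\lambda(\xi)\Pi(\xi)$.

\begin{Lemma}\label{branches}
\begin{enumerate}
\item[(a)] Let $\xi_0\ne0$ and let $e_0$ be an eigenvalue of $E(\xi_0)$. There are finitely many
branches $(\mathcal O,\lambda_l,\Pi_l)$, with $\xi_0\in\mathcal O$ and
$\lambda_l(\xi_0)=e_0+\Sigma(\xi_0)$, such that $\sum_l\Pi_l(\xi)$ is the spectral projection of
$E(\xi)$ for a fixed neighbourhood of $e_0$.
\item[(b)] On any branch, $\langle y\rangle^n\Pi(\xi)$ is bounded and smooth in $\xi$ for all $n$.
\item[(c)] On any branch, $\lambda$ is not constant.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The operator $E(\xi)-E(\xi_0)$ is bounded and real analytic in $\xi$, and $E(R\xi)$ is unitarily
equivalent to $E(\xi)$ for each rotation $R$. By Rellich's theorem \cite[Sec.~VII.3]{Kat} applied
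along a ray, the eigenvalues near $e_0$ are therefore given by finitely many analytic functions
$e_l(|\xi|)$, whose values are distinct for $|\xi|\ne|\xi_0|$. Let $\Pi_*(\xi)$ be the total
projection, which is analytic in $\xi$. Off the sphere $|\xi|=|\xi_0|$ the eigenprojections are
$$
\Pi_l(\xi)=\prod_{l'\ne l}\frac{E(\xi)-e_{l'}(|\xi|)}{e_l(|\xi|)-e_{l'}(|\xi|)}\;\Pi_*(\xi).
$$
This is an analytic function divided by a power of $|\xi|-|\xi_0|$, and it has norm one. Hence it
extends analytically across the sphere.

(b) The operator $\e^{is\cdot y}E(\xi)\e^{-is\cdot y}-E(\xi_0)$ is bounded and smooth in $(s,\xi)$.
So $\Pi_*(\xi)$ is a smooth family of bounded operators in each space $\dom(\langle y\rangle^n)$.
Locally its range has a basis $\Pi_*(\xi)\varphi_j$ with fixed Schwartz functions $\varphi_j$. Since
$\Pi=\Pi_*\Pi$, the claim follows.

(c) The function $\lambda(\xi)-h_3(K-\xi)$ is radial, which settles the case $K\ne0$. Suppose that
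$K=0$ and $\lambda\equiv c$. Then $\Sigma$ is radial and increasing, so $c<\Sigma(\xi)$ for all
$|\xi|>r_1$. If $c$ is an eigenvalue of $H_{12}(\xi)$ for $r_1<|\xi|<r$, then it is a discrete
eigenvalue for $|\xi|=r$. By (a) and the identity theorem it remains an eigenvalue slightly beyond $r$.
Thus $c$ is an eigenvalue for all large $\xi$, which contradicts $H_{12}(\xi)\ge h_3(K-\xi)$.
\end{proof}

By (a), countably many branches account for all the eigenvalues with $\xi\ne0$, and any other branch
has locally the same function $\lambda$ as one of them. A nonconstant real analytic function has a
critical set of measure zero and countably many critical values \cite{Sou72}. Let $\kappa$ be the set
consisting of $\min h$ and, for the three pairs, of the eigenvalues of $H_a(0)$ and the critical values
of the functions $\lambda$. Then $\kappa$ is countable.

The \emph{velocity} of a branch is $w(\xi):=(0,\lambda'(\xi))\in X$. We treat the free channel $a=0$
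as having a single branch, with $\xi:=p$, $\lambda:=h$, $\Pi:=1$ and $w:=h'$. In all cases a point
$\xi$ of a branch is called \emph{regular} if $w(\xi)\in\Omega_a$. The other points form a relatively
closed set of measure zero. Two functions $\lambda$ agree either on the whole of their common domain
or on a set of measure zero. So the operator $\Gamma_a$ of Section \ref{Intro}, which acts as
$I_a(w(\xi))$ on each branch, is a well-defined selfadjoint operator in $\Ran\Pi_a$.

A \emph{branch cut-off} is an operator $G=\chi(\xi)\Pi(\xi)$, where $0\le\chi\le1$ is smooth and has
compact support in the regular points. It commutes with $H_a$, it belongs to $\A$ by Lemma
\ref{branches}.(b), and
\begin{equation}\label{FH}
GvG=w(\xi)G^2.
\end{equation}
For $a=12$ this follows from $v=\big(i[H_a(\xi),y],\partial_\xi H_a(\xi)\big)$ and
$(H_a(\xi)-\lambda(\xi))\Pi(\xi)=0$.

\section{Modified wave operators}\label{Wave}

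In this section we compare the Dollard dynamics with a dynamics in which the interaction $I_a$ is
truncated. Fix $a$ and a real function $I\in C^\infty_{\rm b}(X)$. Let $U_I(t)$, $t\ge1$, be the
propagator of
$$
H_I(t):=H_a+t^{-1}I(Q/t),\qquad U_I(1)=1.
$$
It preserves $\H^1$ and $\dom(Q)$, and $\|QU_I(t)\varphi\|\le\|Q\varphi\|+Ct\|\varphi\|$. Note that
$t^{-1}I(x/t)=I_a(x)$ whenever $I=I_a$ at the point $x/t$. We can arrange $I=I_a$ on any set at
positive distance from $X\setminus\Omega_a$. For an $X$-valued function $w\in C^\infty_{\rm b}$ of
$\xi$ we put
$$
Z(t):=Q-tw(\xi),\qquad D_I(t):=\e^{-itH_a}\e^{-i\ln t\,I(w(\xi))}.
$$
When a branch cut-off $G$ is given, $w$ is the velocity of the branch, modified away from $\supp\chi$
so as to belong to $C^\infty_{\rm b}$.

\begin{Lemma}\label{Dollard}
Let $G$ be a branch cut-off. Then for $\varphi\in\dom(Q)$ and $t\ge1$
\begin{equation}\label{logbound}
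\|Z(t)G^2D_I(t)\varphi\|+\|Z(t)G^2U_I(t)\varphi\|\le C_\varphi(1+\ln t).
\end{equation}
Moreover, $D_I(t)^*G^2U_I(t)$ converges strongly as $t\to\infty$.
\end{Lemma}

\begin{proof}
The operator $Y(t):=GQG-tw(\xi)G^2$ differs from $Z(t)G^2$ by the bounded operator $[G,Q]G$. By
\eqref{FH}, $\e^{itH_a}Y(t)\e^{-itH_a}=GQG$. This gives the bound for $D_I$, and it also gives
$$
\frac\d{\d t}\,U_I(t)^*Y(t)U_I(t)\varphi=it^{-1}U_I(t)^*[I(Q/t),Y(t)]U_I(t)\varphi.
$$
Lemma \ref{comm}, applied to $G$, $[Q,G]$ and $w(\xi)G^2$, shows that
$\|[I(Q/t),Y(t)]\phi\|\le C(t^{-1}\|Q\phi\|+\|\phi\|)$. So the derivative has norm at most
$C_\varphi/t$, and \eqref{logbound} follows. Finally
$$
\frac\d{\d t}\,D_I(t)^*G^2U_I(t)\varphi
=it^{-1}D_I(t)^*\big\{I(w(\xi))G^2-G^2I(Q/t)\big\}U_I(t)\varphi.
$$
By Lemmas \ref{comm} and \ref{subst} and by \eqref{logbound}, this has norm at most
$C_\varphi t^{-2}(1+\ln t)$. The convergence follows on $\dom(Q)$, and then on $\H$.
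\end{proof}

Complex conjugation reverses time and changes $K$ into $-K$. So we only consider the sign $+$ in the
proofs.

\begin{Theorem}\label{existence}
The limits \eqref{waveop} exist. They are isometric on $\Ran\Pi_a$ and intertwine $H_a$ with $H$.
Their ranges are mutually orthogonal subspaces of $\H_{\rm ac}(H)$.
\end{Theorem}

\begin{proof}
The vectors $G^2\varphi$, with $G$ a branch cut-off and $\varphi\in\dom(Q)$, are total in $\Ran\Pi_a$.
Choose $F\in C^\infty_{\rm c}(\Omega_a)$ equal to $1$ near $w(\supp\chi)$, and $I=I_a$ on $\supp F$.
Then $\phi(t):=D_I(t)G^2\varphi$ is the Dollard evolution of $G^2\varphi$. By Lemma \ref{subst} and
\eqref{logbound}, the three vectors
$$
(1-F(Q/t))\phi(t),\qquad F'(Q/t)\phi(t),\qquad\{I(Q/t)-I(w(\xi))\}\phi(t)
$$
have norm at most $C_\varphi t^{-1}(1+\ln t)$. The derivative of $\e^{itH}F(Q/t)\phi(t)$ is
$$
t^{-1}\e^{itH}\big[(v-Q/t)\cdot F'(Q/t)+iF(Q/t)\{I(Q/t)-I(w(\xi))\}+O(t^{-1})\big]\phi(t),
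$$
so it is integrable. This proves the existence of $W_a^+$, which is then isometric on $\Ran\Pi_a$.

The compact sets $w(\supp\chi)$ for different $a$ are disjoint, so the corresponding functions $F$ can
be taken with disjoint supports. This gives the orthogonality. The intertwining property holds because
$\ln(t+s)-\ln t\to0$. Lastly, $H_a$ is absolutely continuous on $\Ran\Pi_a$ because $\lambda'\ne0$
almost everywhere on each branch.
\end{proof}

Lemma \ref{Dollard} treats one branch at a time, and says nothing about the threshold at which the
branches accumulate. The next theorem shows that no probability is lost there.

\begin{Theorem}\label{noatom}
Let $a=12$, $\chi\in C^\infty_{\rm c}(\R^3)$ and $f\in C^\infty_{\rm c}(\R)$. Then for each
$\varphi\in\H$
$$
\lim_{\varepsilon\searrow0}\,\lim_{t\to\infty}\big\|\chi(\xi)f(E/\varepsilon)U_I(t)\varphi\big\|=0.
$$
\end{Theorem}

\begin{proof}
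(i) For $F\in C^\infty_{\rm c}(\R^3\times\R)$, the operator $F(\xi,E)\in\A$ commutes with $H_a$, and
its commutator with $t^{-1}I(Q/t)$ is $O(t^{-2})$. So $U_I(t)^*F(\xi,E)U_I(t)$ converges in norm. The
limit is a $*$-homomorphism in $F$, continuous for the supremum norm, hence it equals
$\int F\,\d\mathsf P$ for a projection-valued measure $\mathsf P$. We have to show that
$\mathsf P(\R^3\times\{0\})=0$.

Suppose on the contrary that $\|\varphi\|=1$ and $\mathsf P(B\times\{0\})\varphi=\varphi$ for some
ball $B$. Choose now $0\le\chi,f\le1$ with $\chi=1$ on $B$ and $f(0)=1$, and put
$$
t_n:=2^n,\qquad G_n:=\chi(\xi)f\big(t_n^{1/2}E\big).
$$
By \eqref{adbound} and Lemma \ref{comm},
\begin{equation}\label{drift}
\|[Q,G_n]\|\le Ct_n^{1/2},\qquad\|[H_I(t),G_n]\|\le Ct_n^{1/2}t^{-2}\quad(t\ge t_n).
\end{equation}
Since $U_I(t)^*G_nU_I(t)\varphi\to\varphi$, integration over $[t_n,\infty)$ gives
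\begin{equation}\label{stay}
\|(1-G_n)U_I(t_n)\varphi\|\le Ct_n^{-1/2}.
\end{equation}

(ii) Fix a large $n_0$ and take $\phi_0\in\dom(Q)$ with $\|\phi_0-U_I(t_{n_0})\varphi\|\le\frac14$.
Define $\phi(t)$ for $t\ge t_{n_0}$ as follows: start from $G_{n_0}\phi_0$, evolve with $H_I(t)$ on
each interval $[t_n,t_{n+1})$, and multiply by $G_{n+1}$ at time $t_{n+1}$. The $G_n$ are
contractions. Hence \eqref{stay} gives
$\|\phi(t)-U_I(t)\varphi\|\le\frac14+C\sum_{n\ge n_0}t_n^{-1/2}$, and for $n_0$ large enough
\begin{equation}\label{lower}
\|\phi(t)\|\ge\textstyle\frac12\qquad(t\ge t_{n_0}).
\end{equation}

(iii) Take $w(\xi):=(0,\Sigma'(\xi))$ in the definitions of $Z(t)$ and $D_I(t)$, so that
$v-w(\xi)=\omega'(P)$. Let $\widetilde G_n$ be defined as $G_n$, with larger cut-off functions such
that $\widetilde G_nG_n=G_n$. It also satisfies \eqref{drift}, so
$\|(1-\widetilde G_n)\phi(t)\|\le Ct_n^{-1/2}$ on $[t_n,t_{n+1})$. By \eqref{symbols} and Lemma
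\ref{threshold}.(b),
$$
\|(v-w(\xi))\phi(t)\|\le Ct^{-1/12}.
$$
Now $\partial_tZ(t)+i[H_I(t),Z(t)]=v-w(\xi)+O(t^{-1})$. Thus the norm of each component of
$Z(t)\phi(t)$ increases by at most $Ct_n^{11/12}$ on $[t_n,t_{n+1})$. By \eqref{drift} it increases by
at most $Ct_n^{1/2}$ at time $t_{n+1}$. Hence $\|Z(t)\phi(t)\|\le Ct^{11/12}$, with $C$ depending on
$\phi_0$. Lemma \ref{subst} then gives
$$
\Big\|\frac\d{\d t}\,D_I(t)^*\phi(t)\Big\|=t^{-1}\big\|\{I(Q/t)-I(w(\xi))\}\phi(t)\big\|
\le Ct^{-13/12}\qquad(t_n<t<t_{n+1}).
$$

(iv) The $G_n$ commute with $D_I(t)$ and with each other. So the vectors $\eta_n:=D_I(t_n)^*\phi(t_n)$
satisfy $\|\eta_{n+1}-G_{n+1}\eta_n\|\le Ct_n^{-1/12}$, and therefore
$$
\|\eta_n\|\le\|G_n\eta_l\|+Ct_l^{-1/12}\qquad(n>l\ge n_0).
$$
By Lemma \ref{threshold}.(a), $E$ is injective, so $G_n\to0$ strongly. Letting $n\to\infty$ and then
$l\to\infty$ we get $\eta_n\to0$, in contradiction with \eqref{lower}.
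\end{proof}

\section{Propagation estimates for $\boldsymbol H$}\label{Prop}

\subsection{Outgoing regions}

If a state moves with a velocity close to $u_0\in X$, then $Q/t$ drifts towards $u_0$. We use two
kinds of regions $\{\rho\ge0\}$ which this drift cannot leave.

{\bf Case 1 (balls):} $u_0\in\Omega_a$ and $\rho(u):=2-|u-u_0|/r$, where
$0<3r<\mathrm{dist}(u_0,X\setminus\Omega_a)$.

{\bf Case 2 (cones):} $a=12$, $u_0=(0,w_0)$ with $w_0\ne0$, $r:=|w_0|/8$, and
$$
\rho(y,z):=\frac1r\Big(\frac{w_0\cdot z}{|w_0|}+\frac{|z|}2-2\sqrt{r^2+y^2}\Big).
$$

In Case 2 one has $u_0\cdot\rho'\ge4$ and $u\cdot\rho'=\rho+2r(r^2+y^2)^{-1/2}\le\rho+2$. So in both
cases
\begin{equation}\label{inward}
(u_0-u)\cdot\rho'(u)\ge1\qquad\textrm{if }0\le\rho(u)\le1.
\end{equation}
We set $J:=\theta\circ\rho$ and $\widetilde J:=\theta\circ(2\rho+1)$. In Case 2 one has
$|z|\ge\sqrt{r^2+y^2}$ on $\supp\widetilde J$. Hence in both cases $\supp\widetilde J$ is at positive
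distance from $X\setminus\Omega_a$. The functions $J$, $\widetilde J$, $u\cdot J'$ and
$u\cdot\widetilde J'$ belong to $C^\infty_{\rm b}$, and $\widetilde JJ=J$, $\widetilde J'J=0$. In
Case 2 we also note that
\begin{equation}\label{cover}
J(y,z)+J(-y,-z)\ge1\qquad\textrm{if }|y|\le r\textrm{ and }|z|\ge8r.
\end{equation}

\begin{Lemma}\label{monotone}
There is $\delta>0$, depending only on $\rho$, with the following property. Let
$G,\widetilde G\in\A$ be selfadjoint, commute with $H_a$, and satisfy
\begin{equation}\label{small}
\widetilde GG=G,\qquad\|\widetilde G(v-u_0)\widetilde G\|\le\delta.
\end{equation}
Then for each $\psi\in\H$:
\begin{enumerate}
\item[(a)] $\|J(Q/s)G\psi\|^2\le\|J(Q/t)G\,\e^{-i(t-s)H}\psi\|^2+Cs^{-1}\|\psi\|^2$ for
$1\le s\le t$.
\item[(b)] If $I=I_a$ on $\supp\widetilde J$, there is $\varphi\in\H$ such that
$GJ(Q/t)^2G\,\e^{-itH}\psi-U_I(t)\varphi\to0$ as $t\to\infty$.
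\end{enumerate}
\end{Lemma}

\begin{proof}
In this proof functions on $X$ are evaluated at $Q/t$. Take $I$ as in (b), and put
$$
\Phi(t):=\widetilde JGJ^2G\widetilde J=GJ^2G+O(t^{-1}).
$$
This operator preserves $\H^1$, and $(H-H_I(t))\widetilde J=0$. So the derivative
$\mathbf D\Phi:=\partial_t\Phi+i(H\Phi-\Phi H)$ does not change if one or both of the operators $H$
are replaced by $H_I(t)$.

By Lemma \ref{comm}, the commutator of $t^{-1}I$ with $\Phi$ is $O(t^{-2})$, and for
$F\in\{\widetilde J,J^2\}$
$$
\partial_tF+i[H_a,F]=t^{-1}(v-Q/t)\cdot F'+O(t^{-2}).
$$
Since $\widetilde J'J=0$, the terms of $\mathbf D\Phi$ in which $\widetilde J$ is differentiated are
$O(t^{-2})$. Write $(J^2)'=\beta^2n$, where $\beta:=\sqrt{(\theta^2)'}\circ\rho$ and
$n\in C^\infty_{\rm b}$ equals $\rho'$ on $\{0\le\rho\le1\}$. Functions in $C^\infty_{\rm b}$ commute
with $v$ and $\widetilde G$ up to $O(t^{-1})$. Therefore
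$$
\mathbf D\Phi=t^{-1}\widetilde JG\beta\Big\{(u_0-Q/t)\cdot n
+\mathrm{Re}\big[n\cdot\widetilde G(v-u_0)\widetilde G\big]\Big\}\beta G\widetilde J+O(t^{-2}).
$$
By \eqref{inward} and \eqref{small}, the first term is nonnegative if $\delta$ is small. So
$M(t):=\mathbf D\Phi+Ct^{-2}\ge0$, and (a) follows by integration.

As $\Phi$ is bounded, we also get
$$
\int_1^\infty\d t\,\big\|M(t)^{1/2}\e^{-itH}\psi\big\|^2\le C\|\psi\|^2,\qquad
\int_1^\infty\d t\,\big\|M(t)^{1/2}U_I(t)\phi\big\|^2\le C\|\phi\|^2.
$$
The derivative of $\langle U_I(t)\phi,\Phi(t)\e^{-itH}\psi\rangle$ is
$\langle U_I(t)\phi,(M(t)-Ct^{-2})\e^{-itH}\psi\rangle$. By the Cauchy--Schwarz inequality, the
integral of its modulus over $[T,\infty)$ tends to $0$ as $T\to\infty$, uniformly in $\|\phi\|\le1$.
Hence $U_I(t)^*\Phi(t)\e^{-itH}\psi$ converges, which proves (b).
\end{proof}

By \eqref{FH}, Condition \eqref{small} holds for two cut-offs $G,\widetilde G$ of the same branch if
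$\widetilde\chi\chi=\chi$ and $\widetilde\chi$ is supported close to a regular point $\xi_0$ with
$w(\xi_0)=u_0$.

\begin{Corollary}\label{inout}
Let $G,\widetilde G$ be cut-offs of the same branch satisfying \eqref{small}, and let $s\ge1$.
\begin{enumerate}
\item[(a)] If $\psi\perp\Ran W_a^+$, then $\|J(Q/s)G\psi\|^2\le Cs^{-1}\|\psi\|^2$.
\item[(b)] For each $\psi\in\H$,
$\limsup_{t\to\infty}\|J(-Q/s)G\,\e^{-itH}\psi\|^2\le Cs^{-1}\|\psi\|^2$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) Choose $I=I_a$ on $\supp\widetilde J\cup w(\supp\widetilde\chi)$. By Lemma \ref{monotone}.(b),
the identity $\widetilde G^2G=G$ and Lemma \ref{Dollard}, we have
$$
GJ(Q/t)^2G\,\e^{-itH}\psi=\widetilde G^2U_I(t)\varphi+o(1)=D_I(t)\eta+o(1)
$$
for some $\eta$ in the closure of $\Ran\widetilde G$. On that subspace $D_I(t)$ is the Dollard
dynamics, so $D_I(t)\eta=\e^{-itH}W_a^+\eta+o(1)$. Thus
$\|J(Q/t)G\,\e^{-itH}\psi\|^2\to\langle\psi,W_a^+\eta\rangle=0$. The same holds for $\e^{isH}\psi$,
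and we conclude by letting $t\to\infty$ in Lemma \ref{monotone}.(a).

(b) The proof of Lemma \ref{monotone}.(a) applies with $(H,Q)$ replaced by $(-H,-Q)$, since this
leaves the velocity unchanged. It gives
$$
\|J(-Q/s)G\,\e^{-itH}\psi\|^2\le\|J(-Q/(s+t))G\psi\|^2+Cs^{-1}\|\psi\|^2.
$$
The first term on the right tends to $0$ because $J(0)=0$.
\end{proof}

\subsection{The Legendre transform of the kinetic energy}

Let $\psi\in\H$ and $t_n\to\infty$. After passing to a subsequence, there is a positive measure $\mu$
on the phase space such that
\begin{equation}\label{measure}
\big\langle\e^{-it_nH}\psi,F(Q/t_n,P)\,\e^{-it_nH}\psi\big\rangle\to\int F(u,p)\,\d\mu(u,p)
\qquad(F\in C^\infty_{\rm c}).
\end{equation}
This is the semiclassical measure with parameter $1/t_n$ \cite[Thm.~5.2]{Zwo}.

\begin{Theorem}\label{Legendre}
Let $\psi=\one_\Delta(H)\psi$ with $\Delta\subset\R$ compact, and suppose that
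\begin{equation}\label{apart}
\lim_{n\to\infty}\big\|\one(|x_{ij}|\le L)\,\e^{-it_nH}\psi\big\|=0
\qquad\textrm{for all }L\textrm{ and all }i<j.
\end{equation}
Then $\mu$ has mass $\|\psi\|^2$ and is supported in $\{(u,p)\mid u=h'(p),\ h(p)\in\Delta\}$.
\end{Theorem}

\begin{proof}
(i) Let $h^*(u):=\sup_p(u\cdot p-h(p))\in(-\infty,\infty]$. For $R\ge1$, the function
$\Lambda_R(u):=\max_{|p|\le R}(u\cdot p-h(p))$ is convex, $R$-Lipschitz and at least $-h(0)$. Moreover
$\Lambda_R-u\cdot\Lambda_R'=-h(\Lambda_R')$ almost everywhere, which is bounded. Let $\Lambda$ be
obtained by mollifying $\Lambda_R$ at scale $R^{-2}$ and subtracting $R^{-1}$. Then $\Lambda$ is
convex, $\Lambda\le h^*$, and $\Lambda'$ and $\Lambda-u\cdot\Lambda'$ belong to $C^\infty_{\rm b}$. As
$R\to\infty$, $\Lambda\to h^*$ pointwise, with a uniform lower bound.

(ii) We prove \eqref{key} for Schwartz functions. Let $A:=\frac12(Q\cdot P+P\cdot Q)$. As in
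\eqref{dilation},
$$
i[H,A]=H+P\cdot h'(P)-h(P)=H+h^*(v)\ge H+\Lambda(v).
$$
By Lemma \ref{comm}, the derivative in \eqref{key} is therefore at most the expectation of
$$
-\mathrm{Re}\big[\Lambda(v)-\Lambda(Q/t)-\Lambda'(Q/t)\cdot(v-Q/t)\big]+O(t^{-1}).
$$
The symbol of the bracket belongs to $C^\infty_{\rm b}$, and it is nonnegative by convexity. So
\eqref{key} follows from the sharp G\aa rding inequality \cite[Thm.~4.32]{Zwo}.

(iii) Let $0<\varepsilon\le1$, and take a Schwartz function $\psi'$ with
$\|\psi-\psi'\|_{\H^1}\le\varepsilon$. Let $\mu'$ be its measure along a further subsequence. The
total variation of $\mu-\mu'$ is at most $C\varepsilon$. The vectors $|P|\e^{-itH}\psi'$ and
$|Q/t|^2\e^{-itH}\psi'$ are bounded for $t\ge1$, the second one by \eqref{adbound}. Hence $\mu'$ has
mass $\|\psi'\|^2$, and \eqref{measure} for $\psi'$ extends to the symbols $h(p)$, $u\cdot p$ and
$\Lambda(u)$. Furthermore,
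$$
|\langle\phi,V_{ij}\phi\rangle|
\le C\|\one(|x_{ij}|\le L)\phi\|\,\|\phi\|_{\H^1}+L^{-1}\|\phi\|^2.
$$
So by \eqref{apart} the expectation of the potential in $\e^{-it_nH}\psi'$ is at most $C\varepsilon$ in
modulus for large $n$. Integrating \eqref{key} over $[1,t_n]$ and dividing by $t_n$, we get
$$
\int\big(h(p)-u\cdot p+\Lambda(u)\big)\,\d\mu'\le C\varepsilon,
$$
with $C$ independent of $R$ and $\varepsilon$. By Fatou's lemma the same holds with $h^*$ in place of
$\Lambda$. The integrand $h(p)-u\cdot p+h^*(u)$ is nonnegative, and it vanishes only if $u=h'(p)$. We
replace it by its minimum with $1$ and let $\varepsilon\to0$. This shows that $\mu$ has mass
$\|\psi\|^2$ and is supported in $\{u=h'(p)\}$.

(iv) If $f\in C^\infty_{\rm c}(\R\setminus\Delta)$, then Lemma \ref{compare} and \eqref{apart} give
$f(H_0)\e^{-it_nH}\psi\to0$. So $h(p)\in\Delta$ on $\supp\mu$.
\end{proof}

\section{Asymptotic completeness}\label{Completeness}

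We now show that a state of the continuous subspace $\H_{\rm c}(H)$ which is orthogonal to all the
channels is zero. The first step is that the particles of such a state are far apart most of the time.

\begin{Lemma}\label{tubes}
Let $\Delta\subset\R\setminus\kappa$ be compact, and let $\psi=\one_\Delta(H)\psi\in\H_{\rm c}(H)$ be
orthogonal to $\Ran W_{12}^+$. Then for each $L>0$
$$
\lim_{T\to\infty}\frac1T\int_0^T\d t\,\big\|\one(|y|\le L)\,\e^{-itH}\psi\big\|^2=0.
$$
\end{Lemma}

\begin{proof}
Let $a=12$, $\|\psi\|=1$ and $\one_L:=\one(|y|\le L)$. For a bounded operator $B$ put
$$
N(B):=\limsup_{T\to\infty}\Big(\frac1T\int_0^T\d t\,\|B\,\e^{-itH}\psi\|^2\Big)^{1/2}.
$$
This is a seminorm with $N(B)\le\|B\|$. It vanishes on compact operators by the RAGE theorem
\cite[Sec.~5.4]{CFKS}.

(i) Let $\xi_0$ be a regular point of a branch. Take Case 2 with $u_0=w(\xi_0)$, and a branch cut-off
$G$ as in Corollary \ref{inout} with $\chi=1$ near $\xi_0$. By \eqref{cover}, for $s\ge1$,
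\begin{align*}
N(G)\le{}&\|\one(|y|>rs)G\|+N\big(\one(|y|\le rs,\,|z|\le8rs)G\big)\\
&+N\big(J(Q/s)G\big)+N\big(J(-Q/s)G\big).
\end{align*}
The first term is at most $C/s$ by Lemma \ref{branches}.(b). The second is zero by compactness. The
last two are at most $Cs^{-1/2}$ by Corollary \ref{inout}, since $\e^{-itH}\psi\perp\Ran W_a^+$ for all
$t$. Hence $N(G)=0$.

(ii) Fix $\varepsilon\in(0,1]$ and a smooth partition of unity $f_-+f_0+f_+=1$ on $\R$, with supports
in $(-\infty,-\varepsilon/2]$, $[-\varepsilon,\varepsilon]$ and $[\varepsilon/2,\infty)$. The set
$$
\big\{(\xi,e)\mid e\in\sigma(E(\xi)),\ e\le-\varepsilon/2,\ e+\Sigma(\xi)\in\Delta\big\}
$$
is compact. Since $\Delta\cap\kappa=\varnothing$, each of its points has $\xi\ne0$ and is regular on
every branch passing through it. Let $\eta\in C^\infty_{\rm c}(\R;[0,1])$ be equal to $1$ on $\Delta$
and supported close enough to $\Delta$, at distance at most $1$. By Lemma \ref{branches}.(a) and
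compactness, there are finitely many cut-offs $G_l$ as in (i) such that
$\|\eta(H_a)f_-(E)\phi\|\le\sum_l\|G_l\phi\|$ for all $\phi$. Thus
$$
N\big(\one_L\eta(H_a)f_-(E)\big)=0.
$$

(iii) On the range of $\eta(H_a)$ the variable $\xi$ is bounded, uniformly in $\varepsilon$. Splitting
at $|k|=\varepsilon^{1/12}$ and using Lemma \ref{threshold}.(b), we get
$$
\|\one_L\eta(H_a)f_0(E)\|\le\big\|\one_L\one(|k|\le\varepsilon^{1/12})\big\|+C\varepsilon^{1/12}
\le C_L\,\varepsilon^{1/12}.
$$

(iv) Let $B:=\one_L\eta(H_a)f_+(E)$ and $\Theta_R:=\theta_R(x_{13})\theta_R(x_{23})$. The function
$\one_L(1-\Theta_R)$ has bounded support, so $(1-\Theta_R)B$ is compact. By Lemmas \ref{comm} and
\ref{compare}, $\Theta_RB(\e^{-isH}-\e^{-isH_a})\to0$ in norm as $R\to\infty$. Hence
$B(\e^{-isH}-\e^{-isH_a})$ is compact for each $s$. Averaging over time shifts $s\in[0,\tau]$, we
obtain
$$
N(B)^2\le\sup_\xi\Big\|\frac1\tau\int_0^\tau\d s\,\e^{isH_a(\xi)}B(\xi)^*B(\xi)\,\e^{-isH_a(\xi)}\Big\|.
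$$
The fiber $B(\xi)$ is compact, and by Lemma \ref{threshold}.(a) it vanishes on the eigenvectors of
$H_a(\xi)$. So for each $\xi$ the norm tends to $0$ as $\tau\to\infty$, by the RAGE theorem. If it is
less than $c$ for some $(\xi,\tau)$, then by continuity it is less than $c+\tau/\tau'$ for
$(\xi',\tau')$ with $\xi'$ near $\xi$ and $\tau'\ge\tau$. Since $B(\xi)$ vanishes outside a compact
set, the convergence is uniform. Thus $N(B)=0$.

(v) The operator $\one_L(\eta(H)-\eta(H_a))$ is compact, by the same argument as in (iv). Therefore
$N(\one_L)=N(\one_L\eta(H_a))\le C_L\,\varepsilon^{1/12}$, and $\varepsilon$ is arbitrary.
\end{proof}

\begin{Theorem}\label{main}
Suppose that Assumption \ref{ass} holds. Then the wave operators \eqref{waveop} exist and
$$
\H_{\rm c}(H)=\Ran W_0^\pm\oplus\Ran W_{12}^\pm\oplus\Ran W_{13}^\pm\oplus\Ran W_{23}^\pm.
$$
\end{Theorem}

\begin{proof}
By Theorem \ref{existence}, it remains to exclude a nonzero $\psi\in\H_{\rm c}(H)$ orthogonal to all
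the $\Ran W_a^+$. Such vectors form a subspace which reduces $H$. The spectral measure of $\psi$ does
not charge the countable set $\kappa$. So we may assume that $\psi=\one_\Delta(H)\psi\ne0$ with
$\Delta\subset\R\setminus\kappa$ compact.

By Lemma \ref{tubes}, applied to the three pairs, there is a sequence $t_n\to\infty$ satisfying
\eqref{apart}. Put $\psi_n:=\e^{-it_nH}\psi$. By Theorem \ref{Legendre} the measure $\mu$ is nonzero,
and each point $(u_0,p_0)\in\supp\mu$ satisfies $u_0=h'(p_0)$. Moreover $u_0\ne0$, since
$\min h\notin\Delta$.

(i) Suppose that $u_0\in\Omega_0$, that is, the three velocities are distinct. Take Case 1 with $a=0$
and $G=\chi(P)$, where $\chi(p_0)=1$ and $\supp\chi$ is small. Corollary \ref{inout}.(a) gives
$J(Q/t_n)\chi(P)\psi_n\to0$. So $\int J(u)^2\chi(p)^2\,\d\mu=0$, which is impossible since
$(u_0,p_0)\in\supp\mu$. Hence at every point of $\supp\mu$ exactly two velocities are equal.

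(ii) We may thus assume that $u_0=(0,w_0)\in\Omega_{12}$ and $p_0=(0,\xi_0)$, with
$w_0=\Sigma'(\xi_0)$. Take Case 1 with $a=12$, and
$$
G:=\chi(\xi)f(E),\qquad\widetilde G:=\widetilde\chi(\xi)\widetilde f(E).
$$
Here the four functions belong to $C^\infty_{\rm c}$ and take values in $[0,1]$, with
$\chi(\xi_0)=f(0)=1$, $\widetilde\chi\chi=\chi$ and $\widetilde ff=f$. We have
$v-u_0=\omega'(P)+(0,\Sigma'(\xi)-\Sigma'(\xi_0))$. So by \eqref{symbols} and Lemma
\ref{threshold}.(b), Condition \eqref{small} holds if the supports are small enough. Lemma
\ref{monotone}.(b) provides $\varphi\in\H$ such that
\begin{equation}\label{last}
GJ(Q/t_n)^2G\psi_n=U_I(t_n)\varphi+o(1).
\end{equation}

By Lemma \ref{compare} and \eqref{apart}, $F(\xi,E)\psi_n-F(\xi,\omega(P))\psi_n\to0$ for each
$F\in C^\infty_{\rm c}$. If $(u,p)\in\supp\mu$ and $u\in\supp J\subset\Omega_{12}$, then particles $1$
and $2$ have the same velocity by (i), so $k=0$ and $\omega(p)=0$. Consequently, for each
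$\varepsilon>0$,
$$
\int J(u)^2\chi(\xi)^2\,\d\mu
=\lim_{n\to\infty}\big\langle\widetilde\chi(\xi)f(E/\varepsilon)\psi_n,GJ(Q/t_n)^2G\psi_n\big\rangle.
$$
By \eqref{last}, the right-hand side is at most
$\|\psi\|\lim_{t\to\infty}\|\widetilde\chi(\xi)f(E/\varepsilon)U_I(t)\varphi\|$. This tends to $0$
with $\varepsilon$ by Theorem \ref{noatom}. So the integral vanishes, which again contradicts
$(u_0,p_0)\in\supp\mu$.
\end{proof}

The next statement combines Theorems \ref{existence} and \ref{main}.

\begin{Corollary}
Suppose that Assumption \ref{ass} holds. Then $H$ has no singular continuous spectrum. The operators
$W^\pm:=\bigoplus_aW_a^\pm$ are unitary from $\bigoplus_a\Ran\Pi_a$ onto $\H_{\rm ac}(H)$. The
scattering operator $S:=(W^+)^*W^-$ is unitary and commutes with $\bigoplus_aH_a$.
\end{Corollary}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{Theorem}{0}
\setcounter{equation}{0}

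We record here the commutator estimates used above. Let $T$ be one of the operators $H$, $H_a$, $E$ or
$\omega(P)$. Then $\e^{is\cdot Q}T\e^{-is\cdot Q}-T$ is a smooth function of $s$ with values in the
bounded operators. Duhamel's formula and the Fourier transformation give
\begin{equation}\label{adbound}
\|\mathrm{ad}_Q^\alpha\,\e^{-itT}\|\le C_\alpha\langle t\rangle^{|\alpha|},\qquad
\|\mathrm{ad}_Q^\alpha f(\sigma T)\|\le C_\alpha\sigma^{|\alpha|}
\qquad(f\in C^\infty_{\rm c}(\R),\ \sigma\ge1).
\end{equation}
In the same way, $F(\xi,E)\in\A$ for $F\in C^\infty_{\rm c}(\R^3\times\R)$.

\begin{Lemma}\label{comm}
Let $F'\in C^\infty_{\rm b}$ and $1\le\sigma\le t$. Let $G$ be a bounded operator or a function of
$P$, with $\|\mathrm{ad}_Q^\alpha G\|\le C_\alpha\sigma^{|\alpha|}$ for $|\alpha|\ge1$. Then
$$
[F(Q/t),G]=t^{-1}F'(Q/t)\cdot[Q,G]+O(\sigma^2t^{-2}).
$$
\end{Lemma}

\begin{proof}
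By scaling we may take $\sigma=1$. By Taylor's formula, the kernel of the remainder is
$t^{-2}\sum_{|\alpha|=2}R_\alpha(x,x')(\mathrm{ad}_Q^\alpha G)(x,x')$, with $R_\alpha$ bounded in
$C^\infty_{\rm b}(X\times X)$ uniformly in $t$. Divide $X$ into unit cubes indexed by
$n\in\mathbb Z^6$. The bounds on the higher commutators imply that the block of
$\mathrm{ad}_Q^\alpha G$ between the cubes $n$ and $n'$ has norm at most $C\langle n-n'\rangle^{-7}$.
Multiplication of the kernel by $R_\alpha$ preserves this bound, as one sees by expanding a smooth
localisation of $R_\alpha$ in a Fourier series. Schur's test concludes the proof.
\end{proof}

\begin{Lemma}\label{subst}
Let $F,w\in C^\infty_{\rm b}$, with $w$ taking values in $X$. Then for $t\ge1$ and $\phi\in\dom(Q)$
$$
\big\|\{F(Q/t)-F(w(P))\}\phi\big\|\le Ct^{-1}\big(\|(Q-tw(P))\phi\|+\|\phi\|\big).
$$
\end{Lemma}

\begin{proof}
Write $F(u)-F(w(p))=R(u,p)\cdot(u-w(p))$ with $R\in C^\infty_{\rm b}$, and quantise with $Q$ to the
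left of $P$. This gives $F(Q/t)-F(w(P))=R(Q/t,P)\cdot(Q/t-w(P))+O(t^{-1})$. The bounds on $R(Q/t,P)$
and on the remainder follow from the Calder\'on--Vaillancourt theorem \cite[Thm.~4.23]{Zwo}.
\end{proof}

\begin{Lemma}\label{compare}
Let $(T,T')$ be $(H,H_a)$ or $(E,\omega(P))$. Let $\Theta_R$, $R\ge1$, be the product of the functions
$\theta_R(x_{ij})$ over the pairs which appear in $T-T'$. Then
$$
\big\|\Theta_R\big(\e^{-isT}-\e^{-isT'}\big)\big\|\le C|s|/R.
$$
Hence $\Theta_R(f(T)-f(T'))=O(R^{-1})$ for $f\in C^\infty_{\rm c}(\R)$. In the second case the same
holds for functions $F(\xi,\cdot\,)$ with $F\in C^\infty_{\rm c}(\R^3\times\R)$.
\end{Lemma}

\begin{proof}
The operators $[T',\Theta_R]$ and $\Theta_R(T-T')$ are $O(R^{-1})$. By Duhamel's formula, both
$\Theta_R\e^{-isT}$ and $\Theta_R\e^{-isT'}$ differ from $\e^{-isT'}\Theta_R$ by $O(|s|/R)$. The other
claims follow by Fourier transformation, since $\xi$ commutes with $E$ and $\omega(P)$.
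\end{proof}

\begin{thebibliography}{99}

\bibitem{BGG83} D. Boll\'e, F. Gesztesy and H. Grosse. Time delay for long-range interactions.
\emph{J. Math. Phys.} 24, 1983.

\bibitem{BO79} D. Boll\'e and T. A. Osborn. Time delay in $N$-body scattering.
\emph{J. Math. Phys.} 20, 1979.

\bibitem{BS19} M. Breeling and A. Soffer. Three-body dispersive scattering. arXiv:1901.09438.

\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon. \emph{Schr\"odinger operators}.
Springer, 1987.

\bibitem{Dam97} M. Damak. On the spectral theory of dispersive $N$-body Hamiltonians.
mp\_arc 97-329.

\bibitem{DS77} P. Deift and B. Simon. A time-dependent approach to the completeness of multiparticle
quantum systems. \emph{Comm. Pure Appl. Math.} 30, 1977.

\bibitem{Der90} J. Derezi\'nski. The Mourre estimate for dispersive $N$-body Schr\"odinger operators.
\emph{Trans. Amer. Math. Soc.} 317, 1990.

\bibitem{Der93} J. Derezi\'nski. Asymptotic completeness of long-range $N$-body quantum systems.
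\emph{Ann. of Math.} 138, 1993.

\bibitem{DG97} J. Derezi\'nski and C. G\'erard. \emph{Scattering theory of classical and quantum
$N$-particle systems}. Springer, 1997.

\bibitem{Dol64} J. D. Dollard. Asymptotic convergence and the Coulomb interaction.
\emph{J. Math. Phys.} 5, 1964.

\bibitem{Ens83} V. Enss. Asymptotic observables on scattering states. \emph{Comm. Math. Phys.} 89,
1983.

\bibitem{Ens85} V. Enss. Quantum scattering theory for two- and three-body systems with potentials of
short and long range. In \emph{Schr\"odinger operators}, Lecture Notes in Math. 1159. Springer, 1985.

\bibitem{Ger91} C. G\'erard. The Mourre estimate for regular dispersive systems.
\emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 54, 1991.

\bibitem{Gra90} G. M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new
proof. \emph{Comm. Math. Phys.} 132, 1990.

\bibitem{Her77} I. W. Herbst. Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$.
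\emph{Comm. Math. Phys.} 53, 1977.

\bibitem{Kat} T. Kato. \emph{Perturbation theory for linear operators}. Springer, second edition,
1976.

\bibitem{RT12} S. Richard and R. Tiedra de Aldecoa. Time delay is a common feature of quantum
scattering theory. \emph{J. Math. Anal. Appl.} 386, 2012.

\bibitem{SS87} I. M. Sigal and A. Soffer. The $N$-particle scattering problem: asymptotic completeness
for short-range systems. \emph{Ann. of Math.} 126, 1987.

\bibitem{SS94} I. M. Sigal and A. Soffer. Asymptotic completeness of $N$-particle long-range
scattering. \emph{J. Amer. Math. Soc.} 7, 1994.

\bibitem{Smi60} F. T. Smith. Lifetime matrix in collision theory. \emph{Phys. Rev.} 118, 1960.

\bibitem{SW23} A. Soffer and X. Wu. The three-quasi-particle scattering problem: asymptotic
completeness for short-range systems. arXiv:2309.10178.

\bibitem{Sou72} J. Sou\v cek and V. Sou\v cek. Morse--Sard theorem for real-analytic functions.
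\emph{Comment. Math. Univ. Carolinae} 13, 1972.

\bibitem{Tie09} R. Tiedra de Aldecoa. Time delay for dispersive systems in quantum scattering theory.
\emph{Rev. Math. Phys.} 21, 2009.

\bibitem{Zie97} L. Zieli\'nski. Asymptotic completeness for multiparticle dispersive charge transfer
models. \emph{J. Funct. Anal.} 150, 1997.

\bibitem{Zwo} M. Zworski. \emph{Semiclassical analysis}. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
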